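\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\F}{\mathcal F}
\newcommand{\So}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\DD}{\mathbb D}
\newcommand{\WW}{\mathbb W}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\go}{\rightsquigarrow}

\title{Exact remote tracking and global exact controllability\\ of rigid bodies in a viscous incompressible fluid}
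\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finitely many rigid bodies immersed in a Navier--Stokes fluid, in dimension two or three, with no-slip or Navier slip boundary conditions. The control is a force acting on an arbitrarily small part of the fluid. We prove that the bodies can be made to perform any collision-free motion of class $H^2$, exactly and at every instant, from any compatible initial velocity in $H^1$. The same control can bring the fluid exactly to rest, or onto any smooth trajectory, provided the prescribed motion ends accordingly. The time is arbitrary, the data are not small, and the solution is strong. The shapes are arbitrary; for a body of revolution the motion is prescribed up to its spin, which cannot be avoided. The proof uses multipole flows of high order, which are negligible at the walls, and an observability inequality for the system with prescribed motion.
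\end{abstract}

\tableofcontents

\section{Introduction}

A bounded smooth domain $\Omega\subset\R^d$, $d\in\{2,3\}$, is filled with a viscous incompressible fluid of density $1$, in which $N$ rigid bodies are immersed. The $i$-th body has constant density $\varrho_i>0$. Its reference shape $\So_i$ is the closure of a bounded smooth domain with center of mass at the origin. A configuration is a point $q=(h_i,Q_i)_{i\le N}$ of $(\R^d\times SO(d))^N$. Along a motion $q(t)$, the bodies, their velocities and the fluid domain are
\[
\So_i(t)=h_i(t)+Q_i(t)\So_i,\qquad u_{\So_i}=h_i'+Q_i'Q_i^*(x-h_i),\qquad \F(t)=\Omega\setminus\bigcup_i\So_i(t).
\]
We write $\Gamma_i=\partial\So_i(t)$, $\Gamma_0=\partial\Omega$ and $u_{\So_0}=0$. The unit normal $\mathbf n$ points out of the fluid.

The control $f$ acts in a non empty open set $\cO\subset\Omega$. With $\nu>0$, $D(u)=\frac12(\nabla u+(\nabla u)^*)$ and $\mathbb T(u,p)=2\nu D(u)-pI_d$, the fluid obeys
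\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\nabla\cdot\mathbb T(u,p)=f1_\cO,\qquad \nabla\cdot u=0\qquad\text{in }\F(t).
\end{equation}
The bodies are moved by the fluid only. If $m_i$, $J_i$, $\omega_i$ are their masses, inertia tensors and angular velocities, then
\begin{equation}\label{Newton}
m_ih_i''=-\int_{\Gamma_i}\mathbb T(u,p)\mathbf n\,d\Gamma,\qquad (J_i\omega_i)'=-\int_{\Gamma_i}(x-h_i)\times\mathbb T(u,p)\mathbf n\,d\Gamma .
\end{equation}
On $\Gamma_i$, $0\le i\le N$, we put $[u]=u-u_{\So_i}$ and impose
\begin{equation}\label{BC}
[u]\cdot\mathbf n=0,\qquad \big(2\nu D(u)\mathbf n+\beta_i[u]\big)_{\rm tan}=0 .
\end{equation}
Here $\beta_i\in[0,\infty]$, and $\beta_i=\infty$ stands for the no-slip condition $[u]=0$. We always extend $u$ by $u_{\So_i}$ in $\So_i(t)$. A \emph{strong solution} of \eqref{NS}--\eqref{BC} has a motion of class $H^2$ and satisfies $u\in H^1_tL^2_x\cap L^2_tH^2_x$, $p\in L^2_tH^1_x$ in the fluid.

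We call $\So_i$ a \emph{body of revolution} if some non-zero rigid velocity field is tangent to $\partial\So_i$, as for a disk or a ball. Such a field is called a \emph{spin}. We assume throughout that
\begin{equation}\label{beta}
\beta_i>0\quad\text{if $\So_i$ is a body of revolution,}
\end{equation}
since otherwise the fluid has no action on the spin.

Our aim is to prescribe the whole motion of the bodies together with the final state of the fluid. Let $\mathcal Q$ be the open set of configurations for which the bodies are disjoint subsets of $\Omega$ and the fluid domain is connected and meets $\cO$. A motion $q:[0,T]\to\mathcal Q$ of class $H^2$ is called \emph{admissible}. A solution \emph{follows} $q$ if at every time each body occupies the set prescribed by $q$. If there is no body of revolution and the solution starts from $q(0)$, this says that its motion is equal to $q$.

A field $u$ is \emph{compatible with $q$ at time $t$} if the following holds. It is divergence free and of class $H^1$ in $\F(t)$. It is rigid in each body, with the normal velocity given by $q$. It satisfies $[u]\cdot\mathbf n=0$ on $\partial\F(t)$, and $[u]=0$ on $\Gamma_i$ when $\beta_i=\infty$.

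\begin{Theorem}\label{main}
Let $T>0$, let $q$ be an admissible motion on $[0,T]$, and let $u^0$ be compatible with $q$ at time $0$. There exist a control $f\in L^2((0,T)\times\cO)^d$ and a strong solution of \eqref{NS}--\eqref{BC} on $[0,T]$ which starts from $(q(0),u^0)$ and follows $q$. Moreover, either of the following can be required in addition.
\begin{itemize}
\item[(i)] Given $u^T$ compatible with $q$ at time $T$ and $\eps>0$, we have $\|u(T)-u^T\|_{H^1(\F(T))}+\|u(T)-u^T\|_{L^2(\Omega)}<\eps$.
\item[(ii)] If on some interval $[T_0,T]$, $T_0<T$, the motion $q$ is smooth and is followed by a smooth solution $\overline u$ of \eqref{NS}--\eqref{BC}, with or without control, we have $u(T)=\overline u(T)$.
\end{itemize}
\end{Theorem}

Choosing for $q$ a path which leaves the initial configuration with the initial velocity and coincides with the target motion near $T$, we obtain global exact controllability in any time.

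\begin{Corollary}\label{cor}
Let $T>0$. From any configuration $q^0\in\mathcal Q$ and any compatible $H^1$ velocity, the system can be driven exactly, at time $T$, onto any smooth trajectory lying in the connected component of $q^0$ in $\mathcal Q$. In particular, the fluid and the bodies can be brought to rest in any configuration of this component. The final orientation of a body of revolution is prescribed up to its rotational symmetry; all the final velocities, spins included, are exact.
\end{Corollary}

The class of motions in Theorem \ref{main} is optimal, since the motion of a strong solution is of class $H^2$. The exception for spins is also necessary. The pressure exerts no torque about an axis of revolution, and the viscous torque of a strong solution belongs to $L^4(0,T)$ by the trace theorem. The axial angular momentum is therefore in $W^{1,4}(0,T)$, and cannot be an arbitrary $H^1$ function.

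Let us describe the earlier work. Local null controllability for one body with no-slip conditions is due to Boulakia and Osses \cite{BO} and Imanuvilov and Takahashi \cite{IT} in dimension two, and to Boulakia and Guerrero \cite{BG} in dimension three; see also \cite{RT}. Djebour \cite{Dj} treated Navier conditions in dimension two, and raised the question of global exact controllability, which Corollary \ref{cor} answers. These results concern small velocities and nearby positions. For large data, Glass, Kolumb\'an and Sueur \cite{GKS1} controlled the final position and velocity of a body in a planar perfect fluid. Kolumb\'an \cite{K1} did the same for a viscous fluid filling the plane, with Navier conditions and without controlling the fluid.

Exact tracking was obtained for the planar Euler equations, disks being excluded, in \cite{GKS2}, and for the stationary Stokes equations in \cite{K2}, in both cases by boundary controls. For the Navier--Stokes equations it is stated as an open problem in \cite{K1,GKS2}. Between them, these two papers also ask about dimension three, no-slip conditions, several bodies and motions of low regularity. Theorem \ref{main} covers all these cases, for distributed controls as in \cite{K1,Dj}.

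For a fluid alone, global results with Navier conditions were proved by Coron \cite{Co} and by Coron, Marbach and Sueur \cite{CMS}. They use a fast potential flow, and the main obstacle is the boundary layer which it creates. This layer is much stronger under the no-slip condition, the setting of a well-known question of J.-L.~Lions; see \cite{CMSZ}. Our proof has to overcome this obstacle, and it remains valid for $N=0$.

Tracking brings further difficulties. As observed in \cite{GKS2}, time cannot be rescaled when the motion is prescribed. Moreover, Newton's laws become constraints on the fluid at every instant. We enforce them by finitely many components of the control, which act instantly on the bodies through the pressure; as in \cite{GKS1,GKS2}, this action is computed with the Kirchhoff potentials. The resulting system is parabolic, but it has no energy inequality. The rest of the control must prevent its blow-up and steer it.

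For this we use the return method of \cite{Co} locally, with a multipole flow of order $n$. It draws the neighboring fluid into a small control ball, where momentum is added, and then puts it back. The deformation is at most $e^{cn}$, while at $R$ radii from the ball the flow is reduced by a factor $R^{-n}$. For large $R$ it is thus invisible to the walls and to the bodies. Repeating this, we imitate forces supported anywhere in the fluid. The successive enlargement of the set of controls is in the spirit of Agrachev and Sarychev \cite{AS} and of its small-time version in \cite{Ne}.

For the exact final condition, we need observability for an adjoint system in which the rigid velocities do not obey Newton's laws. As in \cite{BG,Dj}, we combine a parabolic Carleman estimate for the vorticity with an elliptic one for the velocity. We use them only for compactly supported functions, so that no boundary term appears.

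Section \ref{sec:pre} gives the functional setting, and Section \ref{sec:chg} studies the system with prescribed motion. The multipole flows are built in Section \ref{sec:multi}. Theorem \ref{main}(i) is proved in Section \ref{sec:app}. Section \ref{sec:lin} deals with the linearized system, and Section \ref{sec:it} proves Theorem \ref{main}(ii). The Carleman estimate is proved in the appendix.

\section{Preliminaries}\label{sec:pre}

We fix the admissible motion $q$; from now on $\So_i(t)$ and $\F(t)$ are the sets which it prescribes. We can split $[0,T]$ into finitely many intervals, on each of which $\cO\cap\F(t)$ contains a fixed closed ball. It suffices to prove the theorem on each of them in turn. We therefore assume that
\[
\cO\text{ is a ball and }\overline\cO\subset\F(t)\text{ for all }t\in[0,T].
\]

Let $\varrho$ be equal to $1$ in $\F(t)$ and to $\varrho_i$ in $\So_i(t)$. We set $(u,z)=\int_\Omega\varrho\,u\cdot z\,dx$, with norm $\|\cdot\|$, and define at each time
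\begin{align*}
\HH&=\{u\in L^2(\Omega)^d:\ \nabla\cdot u=0\text{ in }\Omega,\ u\cdot\mathbf n=0\text{ on }\partial\Omega,\ u\text{ is rigid in each body}\},\\
\VV&=\{u\in\HH:\ u\in H^1(\F)^d,\ [u]=0\text{ on }\Gamma_i\text{ if }\beta_i=\infty\},\\
\DD&=\{u\in\VV:\ u\in H^2(\F)^d,\ u\text{ satisfies \eqref{BC}}\}.
\end{align*}
The last two spaces have the norms $\|u\|+\|u\|_{H^1(\F)}$ and $\|u\|+\|u\|_{H^2(\F)}$. Let $\PP$ be the orthogonal projector onto $\HH$. In the fluid, $\PP z-z$ is a gradient. In the sequel, forces defined in the fluid are extended by zero, and derivatives are computed separately in the fluid and in each body.

For $u\in\DD$, let $\cA u$ be equal to $-\nu\Delta u$ in $\F$, and in $\So_i(t)$ to the rigid field such that $\int_{\So_i(t)}\varrho_i\,\cA u\cdot\xi=2\nu\int_{\Gamma_i}D(u)\mathbf n\cdot\xi$ for every rigid $\xi$. Set $A=\PP\cA$. If $z\in\HH$ is of class $H^1$ in $\F$, then
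\begin{equation}\label{green}
(Au,z)=2\nu\int_\F D(u):D(z)\,dx-2\nu\int_{\partial\F}D(u)\mathbf n\cdot[z]\,d\Gamma .
\end{equation}
By the trace inequality, this gives
\begin{equation}\label{lower}
|(Au,z)|\le C\|u\|_\VV^{1/2}\|u\|_\DD^{1/2}\big(\|z\|+\|z\|_{H^1(\F)}\big).
\end{equation}
For $z\in\VV$, the right hand side of \eqref{green} is
\[
\mathfrak a(u,z)=2\nu\int_\F D(u):D(z)\,dx+\sum_{\beta_i<\infty}\beta_i\int_{\Gamma_i}[u]\cdot[z]\,d\Gamma .
\]
The operator $A$, with domain $\DD$, is the nonnegative self-adjoint operator of $\HH$ associated with the form $\mathfrak a$ on $\VV$. This is the standard consequence of Korn's inequality and of the $H^2$ regularity of the Stokes system with Dirichlet or Navier conditions \cite{Ga,BdV}; see \cite{Ta,Wa}.

We shall also use the Bogovski\u{\i} operator of a ball $B$ \cite[Section III.3]{Ga}. It is a linear right inverse of the divergence which maps the functions of $C_c^\infty(B)$ with zero mean into $C_c^\infty(B)^d$, and it is bounded from $H^k$ to $H^{k+1}$ for each $k\ge0$.

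Let $\HH_0\subset\HH$ be the subspace of fields whose rigid velocities are tangent to the $\Gamma_i$, and let $\VV_0=\VV\cap\HH_0$. Since $\HH_0$ is closed and of finite codimension, $\DD\cap\HH_0$ is dense in $\VV_0$. Let $\Xi\subset\HH_0$ be the space of the elements of $\HH$ which vanish in the fluid. It consists of the spins, and is zero if there is no body of revolution. Let $(\xi_k)$ be an orthonormal basis of $\Xi$, and let $(K_j)$ be a basis of the orthogonal complement of $\HH_0$ in $\HH$. Finally, we choose any non-zero function $\chi_\cO\ge0$ in $C_c^\infty(\cO)$ and set
\[
G_j=\PP(\chi_\cO K_j).
\]

\begin{Lemma}\label{lem:fields}
\begin{itemize}
\item[(a)] The fields $K_j$, $G_j$ are smooth on $\overline\F$, the $K_j$ are gradients in $\F$, and the matrix $(G_i,K_j)$ is invertible.
\item[(b)] If $\varphi\in\HH$ is orthogonal to $\Xi$, then $\|\varphi\|\le C\|\varphi\|_{L^2(\F)}$, and $\varphi=\PP f$ for some $f\in L^2(\F)^d$ with $\|f\|\le C\|\varphi\|$.
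\item[(c)] There exist $z_k\in\DD$, vanishing in the bodies, such that $(Az_k,\xi_l)=\delta_{kl}$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) The field $K_j$ is orthogonal to the divergence free fields of $C_c^\infty(\F)^d$, so it is a gradient in $\F$. The same is true of $G_j-\chi_\cO K_j$. The potentials solve Neumann problems with smooth data, hence are smooth; those of the $K_j$ are the harmonic Kirchhoff potentials. Next, $(G_i,K_j)=\int\chi_\cO K_i\cdot K_j$ is a Gram matrix. A combination of the $K_j$ which vanishes on the support of $\chi_\cO$ vanishes in $\F$ by analyticity. It then belongs to $\Xi\subset\HH_0$, so it is zero.

(b) The $L^2(\F)$ norm of $\varphi$ controls its normal trace in $H^{-1/2}(\partial\F)$, and this trace determines the rigid velocities modulo $\Xi$. This proves the inequality. The second assertion follows by duality.

(c) Suppose that $\xi\in\Xi$ satisfies $(Az,\xi)=0$ for all $z\in\DD$ vanishing in the bodies. Then the functional $z\mapsto(Az,\xi)$ on $\DD$ depends only on the rigid velocities of $z$, so it is continuous for the norm of $\HH$. Since $A$ is self-adjoint, $\xi\in\DD$. As $\xi=0$ in the fluid, \eqref{BC} and \eqref{beta} give $\xi=0$. The map $z\mapsto((Az,\xi_l))_l$, restricted to the fields vanishing in the bodies, is therefore onto.
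\end{proof}

\section{Change of variables and the constrained system}\label{sec:chg}

We use the change of variables of \cite{Ta}. Cutting off vector potentials (stream functions if $d=2$) of the rigid velocities given by $q$, we get a divergence free field $u_*$ which is equal to these velocities near the bodies and vanishes near $\partial\Omega\cup\overline\cO$. It satisfies $\|u_*\|_{C^k}\le C_k$ and $\|\partial_tu_*\|_{C^k}\le C_k(1+|q''|)$, and it is smooth in time where $q$ is. Its flow $X(t)$ preserves volume, maps $\F(0)$ onto $\F(t)$, and is rigid near each $\Gamma_i$.

The map $v\mapsto(\nabla X)^{-1}v\circ X$ identifies all the spaces of Section \ref{sec:pre} with those at time $0$. We use this identification without further mention. The corresponding time derivative is
\[
\dot v=\partial_tv+u_*\cdot\nabla v-v\cdot\nabla u_* .
\]
The scalar product, the form $\mathfrak a$ and the projector $\PP$ are then $C^1$ in time. So are $K_j$ and $G_j$ in $\HH$, if we let the $K_j$ represent fixed linear forms defining $\HH_0$. Since $X$ is rigid near the bodies, we can take $\dot\xi_k=\dot z_k=0$. The constants of Section \ref{sec:pre} are uniform in time.

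For $I=(t_1,t_2)\subset(0,T)$, let $\WW(I)=H^1(I;\HH)\cap L^2(I;\DD)\subset C(\overline I;\VV)$, with the norm
\[
\|v\|_{\WW(I)}=\|\dot v\|_{L^2(I;\HH)}+\|v\|_{L^2(I;\DD)}+\sup_I\|v\|_\VV .
\]
Let $\WW_0(I)$ be the subspace of functions with values in $\HH_0$. Put $\cN(u)=\partial_tu+u\cdot\nabla u+\cA u$ and
\[
\cM(v)=\PP\cN(u_*+v)=\dot v+Av+\PP(2v\cdot\nabla u_*+v\cdot\nabla v)+\PP\cN(u_*),
\]
where $\PP\cN(u_*)\in L^2(0,T;\HH)$. A field $u$ is compatible with $q$ if and only if $u-u_*\in\VV_0$. The tracking problem becomes
\begin{equation}\label{red}
v\in\WW_0(I),\qquad \cM(v)=\PP f .
\end{equation}
Indeed, assume \eqref{red} and set $u=u_*+v$. The rigid velocities of $u$ generate a motion of class $H^2$. They differ from those of $q$ by tangent fields, so this motion carries $\So_i(t_1)$ onto $\So_i(t)$. Testing \eqref{red} with divergence free fields of $C^\infty_c(\F)^d$ gives the pressure and \eqref{NS}. In the bodies, $\partial_tu+u\cdot\nabla u$ is the acceleration of the material points, so testing with general elements of $\HH$ then gives \eqref{Newton}. Thus $u$ is a strong solution which follows $q$.

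The next proposition shows that the constraint $v\in\HH_0$ can be maintained by a force $\sum\lambda_j\chi_\cO K_j$.

\begin{Proposition}\label{prop:wp}
Let $L(t):\VV\to\HH$ be a measurable family of linear operators with $\int_I\|L(t)\|^2dt\le M$. Let $r_1\in\VV_0$, $F\in L^2(I;\HH)$ and $E=\|r_1\|_\VV+\|F\|_{L^2(I;\HH)}$. There are $C_M,c_M>0$, independent of $I$, such that the following holds.
\begin{itemize}
\item[(a)] There is a unique pair $r\in\WW(I)$, $\lambda\in L^2(I)$ such that
\begin{equation}\label{lin}
\dot r+Ar+Lr=F+\sum_j\lambda_jG_j,\qquad (r,K_j)=0\ \text{ for all }j,\qquad r(t_1)=r_1 .
\end{equation}
It satisfies $\|r\|_{\WW(I)}+\|\lambda\|_{L^2(I)}\le C_ME$. The same is true for the backward problem, with $-\dot r$ in place of $\dot r$, the roles of $G_j$ and $K_j$ exchanged, and a final value in $\VV$ orthogonal to the $G_j$.
\item[(b)] If $|I|^{1/4}E\le c_M$, then \eqref{lin} with $\PP(r\cdot\nabla r)$ added to the left hand side has a solution with $\|r\|_{\WW(I)}+\|\lambda\|_{L^2(I)}\le2C_ME$.
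\end{itemize}
\end{Proposition}

\begin{proof}
The constraint holds at $t_1$, so it is equivalent to $\frac d{dt}(r,K_j)=0$. This derivative is $(\dot r,K_j)+O(\|r\|)$. Inserting the equation, we obtain a linear system for $\lambda$ with the invertible matrix $(G_i,K_j)$. Thus $\lambda$ is a linear function of $F$ and $r$, and \eqref{lower} gives
\begin{equation}\label{mult}
|\lambda|\le C\big(\|F\|+\|Lr\|+\|r\|_\VV^{1/2}\|r\|_\DD^{1/2}\big).
\end{equation}
We substitute this expression in the equation, which is now free of constraints. We have $\frac d{dt}\mathfrak a(r,r)=2(Ar,\dot r)+O(\|r\|_\VV^2)$. Expanding $\|\dot r+Ar\|^2$, and using \eqref{mult} and Young's inequality, we find
\[
\frac d{dt}\big(\mathfrak a(r,r)+\|r\|^2\big)+c\big(\|\dot r\|^2+\|r\|_\DD^2\big)\le C\|F\|^2+C\big(1+\|L(t)\|^2\big)\|r\|_\VV^2 .
\]
Gronwall's lemma gives the estimate and uniqueness. The equation $\dot r+Ar=F$ is solved in $\WW(I)$ by Galerkin's method, with $\dot r$ as test function. The estimate above is uniform when the other terms are multiplied by a parameter in $[0,1]$, so the method of continuity gives existence. The argument is symmetric in $G_j$ and $K_j$. This proves (a).

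Sobolev's inequalities give $\|r\cdot\nabla\tilde r\|\le C\|r\|_\VV\|\tilde r\|_\VV^{1/2}\|\tilde r\|_\DD^{1/2}$, hence
\begin{equation}\label{bil}
\|r\cdot\nabla\tilde r\|_{L^2(I\times\Omega)}\le C|I|^{1/4}\|r\|_{\WW(I)}\|\tilde r\|_{\WW(I)} .
\end{equation}
Part (b) follows from (a) by the contraction principle.
\end{proof}

In particular, \eqref{red} can be solved for a short time from any datum in $\VV_0$, with $f=\sum\lambda_j\chi_\cO K_j$. Next,
\begin{equation}\label{diff}
\cM(v+r)-\cM(v)=\dot r+Ar+L_vr+\PP(r\cdot\nabla r),\qquad L_vr=\PP(2r\cdot\nabla u_*+v\cdot\nabla r+r\cdot\nabla v),
\end{equation}
and $\|L_v\|\le C(1+\|v\|_\DD)$. Part (b) thus gives the following stability property.

\begin{Corollary}\label{stab}
Let $v\in\WW_0(I)$, $\tilde v_1\in\VV_0$ and $F\in L^2(I;\HH)$. If $E=\|\tilde v_1-v(t_1)\|_\VV+\|F\|_{L^2(I;\HH)}\le c$, there exist $\tilde v\in\WW_0(I)$ and $\lambda\in L^2(I)$ such that
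\[
\cM(\tilde v)=\cM(v)+F+\sum_j\lambda_jG_j,\qquad\tilde v(t_1)=\tilde v_1,\qquad\|\tilde v-v\|_{\WW(I)}\le CE .
\]
The constants $c,C>0$ depend on $v$ and $I$ only through a bound for $\|v\|_{L^2(I;\DD)}$.
\end{Corollary}

\section{Multipole flows}\label{sec:multi}

In this section and in Proposition \ref{prop:kick}, $n$ is a large integer. A constant is \emph{absolute} if it depends only on $d$, and $c,c_0,c_1,\dots$ are positive absolute constants. The letter $\Lambda$ denotes any quantity of the form
\[
\Lambda=Ce^{cn},\qquad c\text{ absolute},\quad C\text{ independent of }n .
\]
It is essential that $C$ may depend on the radius $R$ below, whereas $c$ may not. We write $B_R=B(0,R)$ and $B'=B(\frac32e_1,1)$.

\begin{Lemma}\label{lem:flow}
There is an absolute $R_0\ge6$ such that, for $R\ge R_0$ and $n$ large, there exist $0<S\le\Lambda$, $\theta\in C_c^\infty(B_R)$ and $Z\in C_c^\infty(B_R)^d$, with flow $\Phi_s$, having the following properties.
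\begin{itemize}
\item[(a)] For $|x|>1$, we have $|\theta|<1$ and $Z=\nabla\theta$. The function $\Delta\theta$ vanishes for $\frac12\le|x|\le\frac R2$ and has zero mean on each sphere centered at $0$. For $j\le8$, we have $|\nabla^j\theta|+|\nabla^jZ|\le\Lambda(1+|x|)^{-n}$.
\item[(b)] For each $x\in B'$, we have $\theta(\Phi_Sx)\ge2$ or $\theta(\Phi_{-S}x)\le-2$.
\item[(c)] For $|s|\le S$ and $1\le j\le8$, we have $|\nabla^j\Phi_s|\le\Lambda$.
\end{itemize}
\end{Lemma}

\begin{proof}
\textbf{Step 1: Construction.} Fix a smooth nondecreasing function $b\ge\frac13$ which is constant on $[0,\frac13]$ and satisfies $b(s)=s$ for $s\ge\frac12$. Fix $\chi\in C_c^\infty(B_1;[0,1])$, radial and equal to $1$ on $B_{1/2}$. Fix an even function $h\in C_c^\infty((-3,3);[0,1])$, equal to $1$ on $[-2,2]$ and nonincreasing on $\R_+$. With $\zeta=x_1+ix_2$, set
\[
\Theta=\frac{\zeta^n}{b(|x|)^{2n+d-2}},\qquad\alpha=|\Theta|,\qquad\theta=\chi(x/R)\operatorname{Re}\Theta,\qquad Z=h(\theta)\nabla\theta .
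\]
For $|x|\ge\frac12$, $\Theta$ is the Kelvin transform of the harmonic polynomial $\zeta^n$. For $|x|\ge1$, we have $\alpha\le|x|^{-n}$. Property (a) follows. The field $Z$ need not be divergence free.

We claim that on $B_{R/2}\cap\{|\theta|\le3,\ \zeta\ne0\}$,
\begin{equation}\label{grad}
|\nabla\theta|\ge\frac{n\alpha}{3|\zeta|},\qquad|\nabla^2\theta|\le\frac{cn^2\alpha}{|\zeta|^2},\qquad\text{and hence}\qquad|\nabla^2\theta|\le\frac{9c|\nabla\theta|^2}\alpha .
\end{equation}
The second bound follows by differentiation. For the first, $\nabla\alpha$ is orthogonal to $\nabla\arg\zeta$, so
\[
|\nabla\theta|^2=\theta^2|\nabla\log\alpha|^2+(\alpha^2-\theta^2)\frac{n^2}{|\zeta|^2},\qquad
|\nabla\log\alpha|^2=\frac{n^2}{|\zeta|^2}-\frac{n^2}{|x|^2}+\Big(\frac n{|x|}-(2n+d-2)\frac{b'}b\Big)^2 .
\]
If $|x|\notin(\frac13,\frac12)$, the last square is at least $n^2/|x|^2$. If $|\zeta|\le\frac9{10}|x|$, then $|\zeta|^{-2}-|x|^{-2}\ge\frac19|\zeta|^{-2}$. In the remaining case $\alpha\ge(\frac3{10})^n4^n\ge6$, so $\alpha^2-\theta^2\ge\frac34\alpha^2$. The claim follows in all cases.

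\textbf{Step 2: Proof of (b).} Along a trajectory, $\frac{d\theta}{ds}=h(\theta)|\nabla\theta|^2\ge0$. Let $x\in B'$ with $\theta(x)\ge0$, and follow its trajectory as long as $\theta\le2$. Then $\frac{d\theta}{ds}=|\nabla\theta|^2=|\nabla\theta|\,|\frac{dx}{ds}|$. Within distance $\frac14$ of $B'$, \eqref{grad} gives $|\nabla\theta|\ge e^{-cn}$. Whether the trajectory stays in this neighborhood until $s=1$ or leaves it, we get $\theta(\Phi_1x)\ge e^{-c_1n}$.

From then on the trajectory stays in $\{|x|\le e^{c_1}\}$, which lies in $B_{R/2}$ if $R_0>2e^{c_1}$. By \eqref{grad} and $\alpha\ge\theta$, we have $\frac{d\theta}{ds}\ge e^{-c_2n}$ until $\theta=2$. We can thus take $S=1+2e^{c_2n}$. If $\theta(x)\le0$, we argue backward in time.

\textbf{Step 3: Proof of (c).} We show that along every trajectory
\begin{equation}\label{logbound}
\int_{-S}^S|\nabla Z(\Phi_sx)|\,ds\le cn .
\end{equation}
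Outside $B_{R/2}$, we have $|\nabla Z|\le\Lambda R^{-n}\le1/S$ if $R_0$ and then $n$ are large. Inside, we use $|\nabla Z|\le h|\nabla^2\theta|+|h'||\nabla\theta|^2$. Let $\eta=e^{-c_3n}$ with $c_3$ large.

Where $\alpha\le\eta$, \eqref{grad} and $\alpha|\zeta|^{-2}\le c\alpha^{1-2/n}$ give $h|\nabla^2\theta|\le cn^2\eta^{1/2}\le1/S$. Where $\alpha>\eta$, \eqref{grad} gives
\[
h|\nabla^2\theta|\le\frac c{\max(|\theta|,\eta)}\frac{d\theta}{ds}.
\]
Since $\theta$ is monotone and varies only within $[-3,3]$, the integral of this is at most $c\log(1/\eta)$.

Where $h(\theta)\le\eta$, the inequality $|h'|\le ch^{1/2}$, valid because $h\ge0$ and $h''$ is bounded, gives $|h'||\nabla\theta|^2\le\Lambda\eta^{1/2}\le1/S$. Where $h(\theta)>\eta$, we have $|h'||\nabla\theta|^2=|\frac d{ds}\log h(\theta)|$. The integral of this is at most $2\log(1/\eta)$, by the monotonicity properties of $\theta$ and $h$. This proves \eqref{logbound}.

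By \eqref{logbound}, the propagator of the linearized equation between any two times of $[-S,S]$ is bounded by $e^{cn}$. This is (c) for $j=1$. For $j\ge2$, $\nabla^j\Phi_s$ solves the same linear equation, with a source which is a fixed polynomial in derivatives of $Z$ and lower order derivatives of $\Phi_s$. Duhamel's formula and $S\le\Lambda$ conclude by induction.
\end{proof}

The next lemma makes a field divergence free without creating a far field. We set $[g]_n=\sup_x(1+|x|)^n|g(x)|$.

\begin{Lemma}\label{lem:trunc}
To each $g\in C_c^\infty(B_R)^d$ one can associate linearly a field $g_1$ supported in $\overline B_1$, and a function $\pi$ and a field $e$ supported in $B_{3R}$, such that $\mathcal Tg=g-g_1-\nabla\pi+e$ is divergence free and
\[
\|g_1\|_{H^5}+\|\pi\|_{H^6}\le C\|g\|_{H^5}+\Lambda[g]_n,\qquad\|e\|_{H^5}\le\Lambda R^{-n}[g]_n .
\]
\end{Lemma}

\begin{proof}
Let $\vartheta$ be the multiple of $(1-|x|^2)_+^{2n}$ with integral $1$. Cauchy's estimates for the polynomial $(1-|x|^2)^{2n}$ give $|\partial^\gamma\vartheta|\le\Lambda\,\gamma!$ for $|\gamma|\le n+5$. Hence
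\[
g_1=\sum_{|\gamma|\le n}\frac{(-1)^{|\gamma|}}{\gamma!}\Big(\int y^\gamma g(y)\,dy\Big)\partial^\gamma\vartheta
\]
satisfies $\|g_1\|_{H^5}\le\Lambda[g]_n$.

Let $k$ be a bounded field with harmonic components in $B_{3R/2}$, and let $k_n$ be its Taylor polynomial of degree $n$ at $0$. The mean value property gives $\int g_1\cdot k=\int g\cdot k_n$. The derivative estimates for harmonic functions give $|k-k_n|\le(c|y|/R)^{n+1}\sup|k|$ in $B_R$. Therefore
\begin{equation}\label{mom}
\Big|\int(g-g_1)\cdot k\,dy\Big|\le\Lambda R^{-n}[g]_n\sup|k| .
\end{equation}
Let $\pi_0$ be the Newtonian potential solving $\Delta\pi_0=\nabla\cdot(g-g_1)$. Then $\|\pi_0\|_{H^6(B_{3R})}\le C\|g-g_1\|_{H^5}$. For $|x|\ge2R$, we apply \eqref{mom} to the derivatives of the Newtonian kernel with pole at $x$, and obtain $|\nabla^j\pi_0(x)|\le\Lambda R^{-n}[g]_n$ for $j\le6$.

Let $\pi$ be the product of $\pi_0$ by a fixed function of $C_c^\infty(B_{3R})$ equal to $1$ on $B_{2R}$. The function $\Delta\pi-\nabla\cdot(g-g_1)$ is smooth, has zero mean and vanishes in $B_{2R}$. Its $H^4$ norm is at most $\Lambda R^{-n}[g]_n$. We take for $e$ its image under the Bogovski\u{\i} operator of $B_{3R}$.
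\end{proof}

\section{Approximate controllability with prescribed motion}\label{sec:app}

A \emph{controlled solution} is a solution of \eqref{red} with $f\in L^2(I\times\cO)^d$. For $0\le t_1\le t_2<T$ and $v_1,v_2\in\VV_0$, we write
\[
(t_1,v_1)\go(t_2,v_2)
\]
if, for every $\eps>0$, some controlled solution with $v(t_1)=v_1$ satisfies $\|v(t)-v_2\|_\VV<\eps$ at some time $t\in(t_2,t_2+\eps)$.

By local existence, the end points of a controlled solution are related. The relation is \emph{closed}: it passes to the limit when $v_2$ converges in $\VV$ and $t_2$ converges from above. It is also \emph{transitive}. Indeed, let $v$ be a controlled solution issued from $(t_2,v_2)$. If we reach $(t,\tilde v)$ close to $(t_2,v_2)$ with $t>t_2$, then $\tilde v$ is close to $v(t)$, and Corollary \ref{stab} allows us to continue close to $v$.

Let $J$ be a relatively open interval of $[0,T)$. The following definitions concern open sets whose closures lie in $\F(t)$ for all $t\in J$.
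\begin{itemize}
\item A set $\cU\supset\cO$ is \emph{usable} on $J$ if $(t_1,v(t_1))\go(t_2,v(t_2))$ for every $[t_1,t_2]\subset J$ and every solution $v$ of \eqref{red} on $(t_1,t_2)$ with $f\in L^2((t_1,t_2)\times\cU)^d$.
\item A ball $B$ \emph{admits impulses} on $J$ if $(t,v)\go(t,v+\phi)$ for all $t\in J$, all $v\in\VV_0$ and all divergence free $\phi\in C_c^\infty(B)^d$.
\end{itemize}
The set $\cO$ is usable. We enlarge it by means of the next two statements.

\begin{Proposition}\label{prop:kick}
There is an absolute $R\ge6$ with the following property. Let $\cU$ be usable on $J$ and let $B(x_0,r_0)\subset\cU$. Assume that $\overline B(x_0,5Rr_0)$ lies in $\F(t)$ for $t\in J$ and does not contain $\cO$. If $|x_1-x_0|=\frac32r_0$, then $B(x_1,r_0)$ admits impulses on $J$.
\end{Proposition}

\begin{proof}
We choose the axes and the unit of length so that the two balls are $B_1$ and $B'$. This changes $\nu$, the $\beta_i$ and the geometry, but not the absolute constants. We choose $\chi_\cO$ supported outside $\overline B_{5R}$, and we set
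\begin{equation}\label{param}
B=B_{4R},\qquad\eps=e^{-c_0n},\qquad R=\max(R_0,e^{2c_0}),\qquad\text{so that}\quad\eps^{-2}R^{-n}\le1 .
\end{equation}
The constant $c_0$ is chosen at the end; no exponent $c$ in a quantity $\Lambda$ will depend on it.

We regard the vorticity as the matrix $\curl y=\nabla y-(\nabla y)^*$, where $(\nabla y)_{ij}=\partial_jy_i$. For any fields $y,Y$, with $\omega=\curl y$, we have
\begin{gather}
Y\cdot\nabla y+y\cdot\nabla Y=\nabla(Y\cdot y)+(\curl y)Y+(\curl Y)y,\label{id1}\\
\curl(\omega Y)=\mathcal L_Y\omega:=Y\cdot\nabla\omega+\omega\nabla Y+(\nabla Y)^*\omega .\label{id2}
\end{gather}
We write $\equiv$ for equality modulo $L^2$ fields supported in $\overline B_1$ and gradients of functions compactly supported in $B$. The former are absorbed in the force, and the latter are annihilated by $\PP$.

\textbf{Step 1: Reduction to a regular datum.} Let $t\in J$, $v\in\VV_0$, and let $\phi\in C_c^\infty(B')^d$ be divergence free. Consider the local solution issued from $(t,v)$ with a force $\sum\lambda_j\chi_\cO K_j$. In $B_{5R}$ its velocity solves the unforced Navier--Stokes equations and belongs to $L^\infty_tH^1_x\subset L^\infty_tL^6_x$. By Serrin's interior regularity theorem \cite{Se}, such a solution is smooth in $x$. Hence, at almost every time $t_1>t$ close to $t$, its value $v_1$ belongs to $\DD$ and is smooth on $\overline B$, and $t_1$ is a Lebesgue point of $|q''|^2$.

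Fix such a $t_1$ and let $I=(t_1,t_1+\eps)$. The set $\cU$ is usable, and $\go$ is closed and transitive. It therefore suffices to find solutions of \eqref{red} on $I$, with forces supported in $\overline B_1\cup\cO$, which start from $v_1$ and whose final values tend to $v_1+\phi$ in $\VV$ as $n\to\infty$.

Extend $v_1$ to $I$ by $\dot v_1=0$. Set $\tilde u=u_*+v_1$ and $u_1=\tilde u(t_1)$. Then $\tilde u$ is bounded in $\DD$, and for each $k$
\begin{equation}\label{frozen}
\|\partial_t\tilde u\|_{L^2(I\times\Omega)}+\|\partial_t\tilde u\|_{L^2(I;C^k(\overline B))}\le C\eps^{1/2},\qquad\sup_I\|\tilde u-u_1\|_{C^k(\overline B)}\le C\eps .
\end{equation}

\textbf{Step 2: The approximate solution.} Let $S,\theta,Z,\Phi_s$ be given by Lemma \ref{lem:flow}. We apply the Bogovski\u{\i} operators of $B_1$ and $B_R$ to the inner and outer parts of $-\Delta\theta$. This gives a divergence free field
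\[
U=\nabla\theta+U_1+U_2,\qquad U_1\in C_c^\infty(B_1)^d,\quad U_2\in C_c^\infty(B_R)^d,\quad\|U\|_{H^5}\le\Lambda,\quad\|U_2\|_{H^5}\le\Lambda R^{-n}.
\]
Outside $\overline B_1$ we have $U=Z+U_2$ and $\curl U=\curl U_2$.

Let $s/S$, $b_+$, $b_-$ be fixed smooth functions of $(t-t_1)/\eps$, constant near both ends of $I$, with the following properties. The function $s$ vanishes at both ends and $|s|\le S$. The function $b_\pm$ goes from $0$ to $1$, and varies only while $s=\pm S$. Put $a=s'$, so that $|a|\le\Lambda\eps^{-1}$ and $|a'|\le\Lambda\eps^{-2}$. The fast flow is $aU$. By \eqref{id1}, for $y\in\WW(I)$,
\begin{equation}\label{fast}
\cN(aU+y)\equiv\cN(y)+a(\curl y)Z+a(U_2\cdot\nabla y+y\cdot\nabla U_2)+F_1,
\end{equation}
where $F_1=a'U_2-\nu a\Delta U_2+a^2(\curl U_2)U$. By \eqref{param}, $\|F_1\|_{H^1}+\|aU_2\|_{H^5}\le\Lambda$.

Fix a smooth function $k_0$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set $\phi_+=k_0(\theta\circ\Phi_S)\phi$ and $\phi_-=\phi-\phi_+$. By Lemma \ref{lem:flow}(a) and (b), $\Phi_{\pm S}$ maps the support of $\phi_\pm$ into $\overline B_1$. We transport the momentum as a $1$-form, as in the formulation of \cite{Os}: on $I\times B$, let
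\[
m=(\nabla\Phi_{-s})^*\big((u_1+b_+\phi_++b_-\phi_-)\circ\Phi_{-s}\big),\qquad g=m-u_1-b_+\phi .
\]
Then $\|m\|_{C^5(\overline B)}\le\Lambda$ by Lemma \ref{lem:flow}(c), and
\begin{equation}\label{mom-eq}
\partial_tm+a\big(Z\cdot\nabla m+(\nabla Z)^*m\big)=\sum_\pm b_\pm'(\nabla\Phi_{\mp S})^*(\phi_\pm\circ\Phi_{\mp S}).
\end{equation}
The right hand side is supported in $\overline B_1$. Since $Z\cdot\nabla m+(\nabla Z)^*m=(\curl m)Z+\nabla(Z\cdot m)$, we get
\[
\partial_tm+a(\curl m)Z\equiv0 .
\]
The field $g$ is supported in $B_R$ and vanishes at both ends of $I$. From \eqref{mom-eq} and the decay of $Z$ we have $[\partial_tg]_n\le\Lambda\eps^{-1}$, hence $[g]_n\le\Lambda$. With the notation of Lemma \ref{lem:trunc}, we define
\[
w=\tilde u+b_+\phi+\mathcal Tg .
\]
Then $w-u_*\in\WW_0(I)$ goes from $v_1$ to $v_1+\phi$. Moreover $\|w\|_\DD+\|w\|_{H^5(B)}\le\Lambda$, and $\|\partial_te\|_{H^5}+\|ae\|_{H^5}\le\Lambda$ by \eqref{param}. In $B$ we have $w=\tilde u-u_1+m-g_1-\nabla\pi+e$, and therefore
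\[
\partial_tw+a(\curl w)Z\equiv\partial_t(\tilde u+e)+a\big(\curl(\tilde u-u_1+e)\big)Z .
\]
With \eqref{fast}, this gives $\cN(aU+w)\equiv F_0$, where
\[
F_0=\partial_t(\tilde u+e)+a\big(\curl(\tilde u-u_1+e)\big)Z+w\cdot\nabla w+\cA w+a(U_2\cdot\nabla w+w\cdot\nabla U_2)+F_1 .
\]
The preceding bounds and \eqref{frozen} yield
\begin{equation}\label{F0}
\|F_0\|_{L^2(I\times\Omega)}+\|F_0\|_{L^2(I;H^1(B))}\le\Lambda\eps^{1/2}.
\end{equation}

\textbf{Step 3: The remainder.} Let $\tilde w=w+aU_2$. We look for $r\in\WW_0(I)$ and $\lambda\in L^2(I)$ such that $r(t_1)=0$ and
\begin{equation}\label{rem}
\PP\big(\partial_tr+\cA r+(\tilde w+r)\cdot\nabla r+r\cdot\nabla\tilde w+a(\curl r)Z+F_0\big)=\sum_j\lambda_jG_j .
\end{equation}
By \eqref{fast}, $aU+w+r-u_*$ then solves \eqref{red} with a force supported in $\overline B_1\cup\cO$. Since $a$ vanishes at the ends of $I$, it remains to show that $r$ exists on $I$ and tends to zero in $\WW(I)$.

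For fixed $n$, Proposition \ref{prop:wp}(b) gives a local solution of \eqref{rem}, which can be continued as long as the continuous function $Y(t)=\|r\|_{\WW(t_1,t)}$ is bounded. We apply Proposition \ref{prop:wp}(a) with $Lr=\PP(r\cdot\nabla u_*-u_*\cdot\nabla r)$, treating all the other terms as a source. The constant is then independent of $n$. By \eqref{bil} and \eqref{F0},
\begin{equation}\label{outer}
Y\le\Lambda\Big(\eps^{1/2}+\eps^{1/2}Y+\eps^{1/4}Y^2+\eps^{-1/2}\sup_{(t_1,t)}\|\curl r\|_{L^2(B_R)}\Big).
\end{equation}

\textbf{Step 4: Estimate of the vorticity.} Since $\chi_\cO$ vanishes in $B$, the $G_j$ are gradients there. By \eqref{id1} and \eqref{id2}, $\omega=\curl r$ satisfies in $B$
\begin{equation}\label{vort}
\partial_t\omega+a\mathcal L_Z\omega=\nu\Delta\omega-\mathcal L_{\tilde w+r}\omega-\curl\big(F_0+(\curl\tilde w)r\big).
\end{equation}
Fix $\chi\in C_c^\infty(B;[0,1])$ equal to $1$ on $B_R$, so that $\chi\circ\Phi_s=\chi$. We use the energy
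\[
E(t)=\int\chi^4\big|(\nabla\Phi_s)^*(\omega\circ\Phi_s)\nabla\Phi_s\big|^2dy=\int\chi^4\,\mathcal B(\omega,\omega)\,dx .
\]
The symmetric bilinear form $\mathcal B=\mathcal B_{t,x}$ is defined by the change of variables $x=\Phi_s(y)$. By Lemma \ref{lem:flow}(c), $\Lambda^{-1}\le\mathcal B\le\Lambda$ and $|\nabla\mathcal B|\le\Lambda$. The time derivative of the pull-back of $\omega$ by $\Phi_s$ is the pull-back of $\partial_t\omega+a\mathcal L_Z\omega$. Hence
\[
E'=2\int\chi^4\,\mathcal B(\omega,\partial_t\omega+a\mathcal L_Z\omega)\,dx,
\]
which is justified because $\omega\in L^2_tH^1(B)\cap H^1_tH^{-1}(B)$. We insert \eqref{vort}, so that the large factor $a$ disappears.

After an integration by parts, the viscous term is at most
\[
-\Lambda^{-1}\int\chi^4|\nabla\omega|^2+\Lambda\int\chi^3|\omega||\nabla\omega|\le\Lambda\int\chi^2|\omega|^2 .
\]
In $\mathcal L_{\tilde w+r}\omega$, we integrate the transport term by parts. The contribution of $\mathcal L_{\tilde w+r}\omega$ is then at most $\Lambda\int\chi^2(1+|r|+|\nabla r|)|\omega|^2$. As $\|\chi^2\omega\|_{L^2}\le\Lambda E^{1/2}$, we obtain
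\[
E'\le\Lambda E^{1/2}\big(\|F_0\|_{H^1(B)}+\|r\|_\VV+\|r\|_{W^{1,4}(B)}^2\big).
\]
We have $E(t_1)=0$ and $\|r\|_{W^{1,4}(B)}^2\le C\|r\|_\VV^{1/2}\|r\|_\DD^{3/2}$. Integrating in time and using \eqref{F0}, we get
\[
\sup_{(t_1,t)}\|\curl r\|_{L^2(B_R)}\le\Lambda\big(\eps+\eps Y+\eps^{1/4}Y^2\big).
\]

\textbf{Step 5: Choice of $c_0$.} With \eqref{outer}, this gives $Y\le\Lambda(\eps^{1/2}+\eps^{1/2}Y+\eps^{-1/4}Y^2)$. As long as $Y\le\eps^{1/3}$, we thus have $Y\le Ce^{cn}\eps^{5/12}$, where $c$ is absolute and independent of $c_0$. Choose $c_0=24c$. Then $Y\le Ce^{-cn}\eps^{1/3}\le\frac12\eps^{1/3}$ for large $n$. By continuity, $r$ exists on $I$ and $\|r\|_{\WW(I)}\le\eps^{1/3}$, which tends to $0$.
\end{proof}

\begin{Lemma}\label{lem:split}
If the balls $B^1,\dots,B^k$ admit impulses on $J$ and $\cU=\cO\cup B^1\cup\dots\cup B^k$ is connected, then $\cU$ is usable on $J$.
\end{Lemma}

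\begin{proof}
Consider the sums $f_0+\nabla\pi+\sum_i\phi_i$, where $f_0\in L^2(\cO)^d$, $\pi\in C_c^\infty(\cU)$, and $\phi_i\in C_c^\infty(B^i)^d$ is divergence free. They are dense in $L^2(\cU)^d$. Indeed, a field orthogonal to all of them vanishes in $\cO$ and is divergence free and curl free in $\cU$. It is harmonic, hence zero.

Let $v$ solve \eqref{red} on $I=(t_1,t_2)$ with $f\in L^2(I\times\cU)^d$. We approximate $f$ by step functions of time whose values are such sums. By Corollary \ref{stab}, closedness and transitivity, we may assume that
\[
\cM(v)=\PP f_0+\phi,\qquad f_0\in L^2(I\times\cO)^d,\qquad\phi=\sum_i\phi_i\ \text{ independent of time}.
\]
Divide $I$ into equal intervals of length $\delta$. Let $\sigma_\delta(t)$ be the time elapsed since the last node, and set $v_\delta=v-\sigma_\delta\phi$. This function is bounded in $L^2(I;\DD)$ and jumps by $\delta\phi$ at each node. Between the nodes, $\cM(v_\delta)=\PP f_0+F_\delta$, with $\|F_\delta\|_{L^2(I;\HH)}\le C\delta$.

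We apply Proposition \ref{prop:wp}(b) on the whole of $I$, with $L=L_{v_\delta}$, $F=-F_\delta$ and $r_1=0$. It gives $r_\delta$ with $\|r_\delta\|_{\WW(I)}\le C\delta$. By \eqref{diff}, $v_\delta+r_\delta$ is a controlled solution between consecutive nodes. Each jump, including one at $t_2$, is a finite sum of impulses. Transitivity gives $(t_1,v(t_1))\go(t_2,v(t_2)+r_\delta(t_2))$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
\textbf{Step 1: Covering the fluid.} Let $t_0\in[0,T)$ and $x\in\F(t_0)$. Join $x$ to the center of $\cO$ by a path in $\F(t_0)$. Choose $r_0$ such that $5Rr_0$ is smaller than the radius of $\cO$ and than the distance from the path to $\partial\F(t_0)$. There are points $x_0,\dots,x_k=x$ on the path with $|x_{j+1}-x_j|=\frac32r_0$ and $B(x_0,r_0)\subset\cO$. To find them, start from $x$ and repeatedly take the last point of the path at distance $\frac32r_0$, until the center of $\cO$ is within this distance.

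Let $J$ be a small neighborhood of $t_0$. Using Proposition \ref{prop:kick} and Lemma \ref{lem:split} alternately, we see that the overlapping balls $B(x_j,r_0)$, $j\ge1$, admit impulses on $J$. A compact subset of $\F(t_0)$ is covered by $\cO$ and finitely many such chains. By Lemma \ref{lem:split}, it lies in a set which is usable near $t_0$.

\textbf{Step 2: Arbitrary forces in the fluid.} Let $v$ solve \eqref{red} on $(t_1,t_2)$, $t_2<T$, with any square integrable force $f$ in the fluid. We claim that $(t_1,v(t_1))\go(t_2,v(t_2))$. By Corollary \ref{stab} and closedness, we may assume that $f$ vanishes within a fixed distance of $\partial\F(t)$. By Step 1 and compactness, $[t_1,t_2]$ splits into finitely many intervals on each of which $f$ is supported in a usable set. The claim follows by transitivity.

\textbf{Step 3: Joining two states.} We show that $(t_1,v_1)\go(t_2,v_2)$ for all $t_1<t_2<T$ and $v_1,v_2\in\VV_0$. Following a local solution for a short time, we may assume $v_1\in\DD$. By density, we may assume $v_2\in\DD$. Let $v^0$ be the affine function of time from $v_1$ to $v_2$ on $I=(t_1,t_2)$. By Lemma \ref{lem:fields}(b), only the spin components $\alpha_k=(\cM(v^0),\xi_k)\in L^2(I)$ prevent $\cM(v^0)$ from being a force in the fluid.

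Take $\alpha_k^j\in C_c^\infty(I)$ converging to $\alpha_k$ in $L^2(I)$, and set $v^j=v^0-\sum_k\alpha_k^jz_k$. These functions join $v_1$ to $v_2$ and are bounded in $L^2(I;\DD)$. Since the $z_k$ vanish in the bodies, Lemma \ref{lem:fields}(c) gives $(\cM(v^j),\xi_k)=\alpha_k-\alpha_k^j$. We apply Corollary \ref{stab} to $v^j$ with $F=-\sum_k(\alpha_k-\alpha_k^j)\xi_k$. It gives $\tilde v^j\in\WW_0(I)$ with $\tilde v^j(t_1)=v_1$, $\tilde v^j(t_2)\to v_2$ and $\cM(\tilde v^j)\perp\Xi$. By Lemma \ref{lem:fields}(b), Step 2 applies to $\tilde v^j$, and we conclude by closedness.

\textbf{Step 4: The final time.} By density we may assume $v^T=u^T-u_*(T)\in\DD$. Regard $v^T$ as a constant function of time. Then $\|\cM(v^T)\|_{L^2(T-\delta,T;\HH)}\to0$ as $\delta\to0$. By Step 3, a controlled solution issued from $u^0-u_*(0)$ comes arbitrarily close to $v^T$ at some time $t\in(T-\delta,T)$. For small $\delta$, Corollary \ref{stab} with $F=-\cM(v^T)$ extends it to $[t,T]$ as a controlled solution which stays as close to $v^T$ as we wish. This proves (i), and the first assertion of the theorem follows by taking $u^T=u_*(T)$.
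\end{proof}

\section{Observability and control of the linearized system}\label{sec:lin}

Let $\overline u$ be as in Theorem \ref{main}(ii). On $I=(t_1,t_2)\subset(T_0,T)$, we consider the linearized system
\begin{equation}\label{linz}
\PP(\partial_ty+\overline u\cdot\nabla y+y\cdot\nabla\overline u)+Ay=\PP f+F+\sum_j\lambda_jG_j,\qquad(y,K_j)=0,
\end{equation}
and its adjoint
\begin{equation}\label{adj}
\PP\big(-\partial_t\varphi-\overline u\cdot\nabla\varphi+(\nabla\overline u)^*\varphi\big)+A\varphi=\sum_j\mu_jK_j,\qquad(\varphi,G_j)=0 .
\end{equation}
No variation of the domain appears, because the motion is prescribed. Proposition \ref{prop:wp}(a) applies to both systems, with constants independent of $I$. The field $\overline u$ transports the fluid and the bodies and preserves volume. Hence, for $y,\varphi\in\WW(I)$,
\begin{equation}\label{rey}
\frac d{dt}(y,\varphi)=(\partial_ty+\overline u\cdot\nabla y,\varphi)+(y,\partial_t\varphi+\overline u\cdot\nabla\varphi).
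\end{equation}
From now on, the constants $c,C$ may depend on the geometry and on $\overline u$, but not on $\tau$ or $I$.

\begin{Proposition}\label{prop:obs}
There are $c,C>0$ such that, if $\tau$ is large and $|I|=2\tau^{-1/10}$, every solution $\varphi\in\WW(I)$ of \eqref{adj} satisfies
\begin{equation}\label{obs}
\|\varphi(t_1)\|\le e^{C\tau}\|\varphi\|_{L^2(I\times\cO)}+e^{-c\tau}\|\varphi\|_{L^2(I;\HH)} .
\end{equation}
\end{Proposition}

\begin{proof}
\textbf{Step 1: The weights.} Fix a ball $\cO_1$ with $\overline{\cO}_1\subset\cO$. By \cite[Lemma 1.1]{FI}, there is a smooth function $\eta_0$ on $\overline{\F(0)}$ which is positive in $\F(0)$, vanishes on the boundary and has no critical point in $\overline{\F(0)}\setminus\cO_1$. Set $\eta=\eta_0\circ X(t)^{-1}$ and $\Psi=e^{\lambda_0\eta}-1$, where $\lambda_0$ is given by Lemma \ref{lem:carl}. Then $\Psi$ is comparable to the distance to $\partial\F(t)$. Let $M=\max\Psi$, let $\ell=\tau^{-1/10}$, and let $t_c$ be the midpoint of $I$. We set
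\[
\gamma(t)=8M\ell^{-2}(t-t_c)^2,\qquad\psi=\tau(\Psi-\gamma),\qquad\rho(t)=\chi_1(t)e^{-\tau\gamma(t)} .
\]
Here $\chi_1$ is a cutoff equal to $1$ for $|t-t_c|\le\ell/2$ and to $0$ for $|t-t_c|\ge3\ell/4$, with $|\chi_1'|\le C/\ell$. Where $\chi_1'\ne0$, we have $\gamma\ge2M$ and $\psi\le-M\tau$. In particular, $|\rho'|\le C\tau^{11/10}\rho+C\ell^{-1}e^{-2M\tau}$. Define
\[
\mathcal E=e^{2M\tau}\|\varphi\|_{L^2(I\times\cO)}+e^{-M\tau/2}\|\varphi\|_{L^2(I;\HH)},\qquad Y=\tau^{11/10}\|\rho\varphi\|_{L^2(I;\HH)}+\mathcal E .
\]
The field $\rho\varphi$ solves \eqref{adj} with the additional source $-\rho'\varphi$, and vanishes at $t_2$. By Proposition \ref{prop:wp}(a),
\begin{equation}\label{maxreg}
\|\rho\varphi\|_{\WW(I)}+\|\rho'\varphi\|_{L^2(I;\HH)}\le CY .
\end{equation}
The same argument with a simple cutoff in place of $\rho$ gives
\begin{equation}\label{smooth}
\|\varphi\|_{\WW(t_1,t_c+3\ell/4)}\le C\ell^{-1}\|\varphi\|_{L^2(I;\HH)} .
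\end{equation}

\textbf{Step 2: Interior estimate.} The $K_j$ are gradients in the fluid. By \eqref{adj}, $\omega=\curl\varphi$ therefore satisfies there
\[
|\partial_t\omega+\nu\Delta\omega|\le C(|\nabla\omega|+|\nabla\varphi|),\qquad|\Delta\varphi|\le C|\nabla\omega| .
\]
Let $\chi=\chi_1k_0(\tau\Psi)$, where $k_0$ is smooth, $k_0=0$ on $(-\infty,1]$ and $k_0=1$ on $[2,\infty)$. Set
\[
\mathcal J=\iint e^{2\psi}\chi^2\big(\tau^3|\omega|^2+\tau|\nabla\omega|^2+\tau^3|\varphi|^2+\tau|\nabla\varphi|^2\big)\,dx\,dt .
\]
We apply Lemma \ref{lem:carl} to the components of $\chi\omega$ with $\kappa=1/\nu$, and to those of $\chi\varphi$ with $\kappa=0$. There are four kinds of terms on the right hand side.

The terms $\chi^2(|\nabla\omega|^2+|\nabla\varphi|^2)$ are absorbed by $\mathcal J$. The terms containing a derivative of $k_0(\tau\Psi)$ are supported in $\{\tau\Psi\le2\}$, where $\chi_1e^\psi\le e^2\rho$. They are bounded by $C\tau^4\|\rho\varphi\|_{L^2(I;\DD)}^2\le C\tau^4Y^2$. The term containing $\chi_1'$ is bounded by $C\ell^{-4}e^{-2M\tau}\|\varphi\|_{L^2(I;\HH)}^2\le\mathcal E^2$, by \eqref{smooth}. It remains to treat the local terms. We write $|\omega|^2=2\omega:\nabla\varphi$, insert a cutoff of $C_c^\infty(\cO)$ and integrate by parts. Since $\chi=\chi_1$ on $\cO$, this gives
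\[
\tau^3\iint_{I\times\cO_1}e^{2\psi}\chi^2|\omega|^2\le C\tau^3\iint_{I\times\cO}e^{2\psi}\chi^2\big(\tau|\omega|+|\nabla\omega|\big)|\varphi|\le C\mathcal J^{1/2}\tau^{5/2}e^{M\tau}\|\varphi\|_{L^2(I\times\cO)}\le\mathcal J^{1/2}\mathcal E .
\]
The local term in $\varphi$ is at most $\mathcal E^2$. Altogether, $\mathcal J\le C\tau^4Y^2$.

Let $\delta=\tau^{-19/20}$, and let $\F_\delta(t)$ be the set of points of $\F(t)$ at distance more than $\delta$ from the boundary. There $\tau\Psi\ge c\tau^{1/20}$, so $\chi e^\psi\ge\rho\exp(c\tau^{1/20})$. This gain exceeds every power of $\tau$, and we obtain
\begin{equation}\label{interior}
\|\rho\varphi\|_{L^2(I;H^1(\F_\delta))}\le\delta^3Y .
\end{equation}

\textbf{Step 3: The layer near the boundary.} Integration along the normals gives $\|y\|_{L^2(\F)}\le C\delta\|\nabla y\|_{L^2(\F)}+C\|y\|_{L^2(\F_\delta)}$ for $y\in H^1(\F)$. We apply this to $\varphi$ and to $\nabla\varphi$. The layer has measure $O(\delta)$, so \eqref{maxreg} and \eqref{interior} yield
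\begin{equation}\label{layer}
\|\rho\varphi\|_{L^2(I;L^2(\F))}\le C\delta^2Y,\qquad\|\rho\varphi\|_{L^2(I;L^1(\F))}\le C\delta^{5/2}Y .
\end{equation}

\textbf{Step 4: The spins.} Let $\sigma_k=(\varphi,\xi_k)$ and $p_k=(\varphi,z_k)$. The fields $z_k$ are bounded and vanish in the bodies, so $|p_k|\le C\|\varphi\|_{L^1(\F)}$. They are orthogonal to the $K_j$. By \eqref{rey}, \eqref{adj} and Lemma \ref{lem:fields}(b), (c),
\[
p_k'=(\varphi,Az_k)+O\big(\|\varphi\|_{L^2(\F)}\big)=\sigma_k+O\big(\|\varphi\|_{L^2(\F)}\big).
\]
We multiply by $\rho^2\sigma_k$ and integrate by parts in time. With norms in $L^2(I)$, \eqref{maxreg} and \eqref{layer} give
\[
\|\rho\sigma_k\|^2\le\big(\|(\rho\sigma_k)'\|+\|\rho'\sigma_k\|\big)\|\rho p_k\|+C\delta^2Y\|\rho\sigma_k\|\le C\delta^{5/2}Y^2+\tfrac12\|\rho\sigma_k\|^2 .
\]
With \eqref{layer} and Lemma \ref{lem:fields}(b), we get $\|\rho\varphi\|_{L^2(I;\HH)}\le C\delta^{5/4}Y=C\tau^{-19/16}Y$. Since $\frac{19}{16}>\frac{11}{10}$, it follows that $Y\le2\mathcal E$ for large $\tau$.

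Finally, $\rho(t_c)=1$, so \eqref{maxreg} gives $\|\varphi(t_c)\|_\VV\le C\mathcal E$. Proposition \ref{prop:wp}(a) gives $\|\varphi(t_1)\|\le C\|\varphi(t_c)\|_\VV$, and \eqref{obs} follows.
\end{proof}

\begin{Proposition}\label{prop:lin}
There are $c_*,C_*>0$ such that the following holds for large $\tau$ and $|I|=2\tau^{-1/10}$. For each $y_1\in\VV_0$ there is $f\in L^2(I\times\cO)^d$ such that the solution of \eqref{linz} with $F=0$ and $y(t_1)=y_1$ satisfies
\[
\|y(t_2)\|_\VV\le e^{-c_*\tau}\|y_1\|_\VV,\qquad\|f\|_{L^2}+\|\lambda\|_{L^2}+\|y\|_{\WW(I)}\le e^{C_*\tau}\|y_1\|_\VV .
\]
\end{Proposition}

\begin{proof}
By \eqref{obs} and the Hahn--Banach theorem, there exist $f$ and $F$, with $\|f\|_{L^2(I\times\cO)}\le e^{C\tau}\|y_1\|$ and $\|F\|_{L^2(I;\HH)}\le e^{-c\tau}\|y_1\|$, such that
\[
-(y_1,\varphi(t_1))=\int_I(\PP f+F,\varphi)\,dt
\]
for all solutions of \eqref{adj}. Let $\tilde y$ solve \eqref{linz} with these $f$, $F$ and with $\tilde y(t_1)=y_1$. Because of the two constraints, the multipliers do not contribute to \eqref{rey}, and $\frac d{dt}(\tilde y,\varphi)=(\PP f+F,\varphi)$. Thus $(\tilde y(t_2),\varphi_2)=0$ for every $\varphi_2\in\VV$ orthogonal to the $G_j$.

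By density, $\tilde y(t_2)$ is a combination of the $G_j$. It is orthogonal to the $K_j$, so it vanishes by Lemma \ref{lem:fields}(a). Replacing $F$ by $0$ changes the solution by at most $Ce^{-c\tau}\|y_1\|$ in $\WW(I)$. Both estimates now follow from Proposition \ref{prop:wp}(a).
\end{proof}

\section{Iteration and exact controllability}\label{sec:it}

We iterate Proposition \ref{prop:lin} on shrinking intervals, in the manner of Lebeau and Robbiano \cite{LR}. The nonlinear term is treated as a quadratic error at each step, as in \cite{ACU}.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
The field $u=\overline u+y$ solves the tracking problem if $y$ solves \eqref{linz} with $F=-\PP(y\cdot\nabla y)$. Its control is the sum of that of $\overline u$, of $f$ and of $\sum\lambda_j\chi_\cO K_j$.

Set $L_*=2C_*+c_*$ and $\kappa_*=1+c_*/(2L_*)$. Let $\tau$ be large, $|I|=2\tau^{-1/10}$ and $\|y_1\|_\VV\le e^{-L_*\tau}$. Let $f$ and $y^0$ be the control and the solution of Proposition \ref{prop:lin}. We look for $y=y^0+r$ with $r(t_1)=0$. The equation for $r$ is of the type of Proposition \ref{prop:wp}(b), with $M$ independent of $\tau$ and with the source $-\PP(y^0\cdot\nabla y^0)$. By \eqref{bil}, it has a solution with
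\[
\|r\|_{\WW(I)}\le Ce^{2C_*\tau}\|y_1\|_\VV^2\le Ce^{-(L_*+c_*)\tau},
\]
and its multipliers satisfy the same bound. For large $\tau$ we therefore have
\begin{equation}\label{iter}
\|y(t_2)\|_\VV\le e^{-L_*\kappa_*\tau},\qquad\|y\|_{\WW(I)}+\|f\|_{L^2}+\|\lambda\|_{L^2}\le e^{-c_*\tau}.
\end{equation}

Let $\tau_j=\kappa_*^j\tau_0$ and $T_1=T-\sum_{j\ge0}2\tau_j^{-1/10}$. We fix $\tau_0$ so large that \eqref{iter} holds for $\tau\ge\tau_0$ and that $T_1>T_0$. By part (i) on $[0,T_1]$, some solution starts from $(q(0),u^0)$, follows $q$ and satisfies
\[
\|u(T_1)-\overline u(T_1)\|_\VV\le e^{-L_*\tau_0}.
\]
We then apply \eqref{iter} with $\tau=\tau_j$ on the successive intervals of length $2\tau_j^{-1/10}$, which fill $[T_1,T)$. The bounds $e^{-c_*\tau_j}$ are summable. Hence the control is square integrable, $y\in\WW_0(T_1,T)$, and $y(T)=0$. The solution is strong on $[0,T]$, follows $q$, and satisfies $u(T)=\overline u(T)$.
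\end{proof}

\appendix
\section{Carleman estimate for the heat and Laplace operators}

The following lemma is the classical computation of Fursikov and Imanuvilov \cite{FI}, for compactly supported functions and a moving weight. The function $\eta$ and the ball $\cO_1$ are those of Proposition \ref{prop:obs}, and $\mathcal G=\{(t,x):t\in I,\ x\in\F(t)\}$ with $I\subset(T_0,T)$.

\begin{Lemma}\label{lem:carl}
There exist $\lambda_0,\tau_*,C>0$, independent of $I$, with the following property. Let $\tau\ge\tau_*$, $\kappa\in\{0,1/\nu\}$ and $\psi=\tau(e^{\lambda_0\eta}-1-\gamma(t))$, where $\gamma$ is smooth and $|\gamma'|+|\gamma''|\le\tau^{1/2}$ on $I$. If $y$ has compact support in $\mathcal G$, and $y$, $\nabla y$, $\kappa\partial_ty+\Delta y$ belong to $L^2$, then
\[
\iint_{\mathcal G}e^{2\psi}\big(\tau^3y^2+\tau|\nabla y|^2\big)\le C\iint_{\mathcal G}e^{2\psi}|\kappa\partial_ty+\Delta y|^2+C\tau^3\iint_{I\times\cO_1}e^{2\psi}y^2 .
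\]
\end{Lemma}

\begin{proof}
By mollification we may assume that $y$ is smooth. For $z=e^\psi y$, we have $e^\psi(\kappa\partial_t+\Delta)y=P_1z+P_2z$, where
\[
P_1=\Delta+|\nabla\psi|^2-\kappa\partial_t\psi,\qquad P_2=\kappa\partial_t-2\nabla\psi\cdot\nabla-\Delta\psi .
\]
Integrations by parts give
\[
2\iint P_1z\,P_2z=\iint4\nabla^2\psi(\nabla z,\nabla z)+\big(4\nabla^2\psi(\nabla\psi,\nabla\psi)-\Delta^2\psi+\kappa^2\partial_t^2\psi-4\kappa\nabla\psi\cdot\nabla\partial_t\psi\big)z^2 .
\]
Let $b=\tau\lambda_0e^{\lambda_0\eta}$, so that $\nabla\psi=b\nabla\eta$ and $\nabla^2\psi=b(\lambda_0\nabla\eta\otimes\nabla\eta+\nabla^2\eta)$. Below, $C_0$ and $C_1$ are independent of $\lambda_0$, while $C$ may depend on it. The identity yields
\[
2\iint P_1z\,P_2z\ge-C_0\iint b|\nabla z|^2+\iint b^3\big(4\lambda_0|\nabla\eta|^4-C_0\big)z^2-C\tau^2\iint z^2 .
\]
Multiplying $P_1z$ by $bz$, we also find
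\begin{align*}
\iint b|\nabla z|^2&=-\iint bz\,P_1z+\iint\big(b|\nabla\psi|^2-\kappa b\,\partial_t\psi+\tfrac12\Delta b\big)z^2\\
&\le\frac1{C_0+1}\iint|P_1z|^2+\iint b^3|\nabla\eta|^2z^2+C\tau^{5/2}\iint z^2 .
\end{align*}
Combining the two inequalities, we obtain
\[
\iint|P_1z+P_2z|^2\ge\iint b|\nabla z|^2+\iint b^3\big(4\lambda_0|\nabla\eta|^4-C_1\big)z^2-C\tau^{5/2}\iint z^2 .
\]
Since $X(t)$ is the identity on $\cO$, $|\nabla\eta|$ is bounded below outside $\cO_1$. We fix $\lambda_0$ so that $4\lambda_0|\nabla\eta|^4\ge C_1+1$ there, and then take $\tau_*$ large. The lemma follows from $e^\psi|\nabla y|\le|\nabla z|+C\tau|z|$.
\end{proof}

\end{document}
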